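# A polynomial-time approximation scheme for weighted matroid parity

Claude

*Autonomous unpublished manuscript*

## Abstract

Matroid parity is the common generalization of matroid intersection and graph matching. In 2010, Lee, Sviridenko and Vondrák gave a polynomial-time approximation scheme (PTAS) for the unweighted problem in general matroids and left the weighted problem open. To our knowledge, the best ratio known with weights has remained the 1/2 of the greedy algorithm.

We give a deterministic PTAS for arbitrary weights and arbitrary matroids given by an independence oracle. It makes $n^{O(1/\varepsilon)}$ queries, which is optimal up to the constant in the exponent. This bound is new even without weights.

We also prove that plain local search is a PTAS, which gives a $(1/2-\varepsilon)$-approximation for monotone submodular objectives. Finally, we answer a question of Dudeja and Grilnberger by giving a non-adaptive weighted-to-unweighted reduction for $(1-\varepsilon)$-approximate matroid intersection with $\mathrm{poly}(1/\varepsilon)$ overhead.

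## 1. Introduction

Let $M$ be a matroid, given by an independence oracle, whose ground set is partitioned into a set $E$ of $n$ pairs called *lines*. For $F\subseteq E$, let $V(F)$ be the union of the lines in $F$. Call $F$ a *matching* if $V(F)$ is independent. Given $w:E\to\mathbb Q_{\ge0}$, the *weighted matroid parity problem* asks for a matching of maximum weight.

We write $\mathrm{opt}(G)$ for the maximum weight of a matching inside $G\subseteq E$, and $\mathrm{opt}=\mathrm{opt}(E)$. The maximum size of a matching is $\nu$, and we assume $\nu\ge1$. The matroid matching problem, in which pairs may overlap, reduces to this form by taking parallel copies of elements. The intersection of matroids $M_1$ and $M_2$ is the case $M=M_1\oplus M_2$.

### Previous results

For linearly represented matroids, the problem is solvable in polynomial time. This is due to Lovász [16] without weights and to Iwata and Kobayashi [10] with weights. For general matroids, an exact solution needs exponentially many queries [11, 16].

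For the **unweighted** problem in general matroids, Fujito [7] obtained the ratio $2/3$. Lee, Sviridenko and Vondrák [15] obtained a PTAS by local search. Their exchanges have size exponential in $1/\varepsilon$, so the running time is $n^{2^{O(1/\varepsilon)}}$.

For the **weighted** problem, greedy has ratio $1/2$ [13], and the existence of a PTAS was left open in [15]. Soto [20] gave one for strongly base orderable matroids. Recent work on weighted matroid $k$-parity improves on greedy for larger $k$. The factors $(k+1)/(2\ln 2)$ of [18] and $(k+1)\ln2$ of [5] both exceed 2 at $k=2$, and the factor $k/2+o(k)$ of [19] is asymptotic. Dudeja and Grilnberger [3] reduced weighted matroid parity to the case of bounded weights, but their step from bounded weights to unit weights applies only to matroid intersection.

### New results

**Theorem 1 (main theorem).** For every integer $s\ge1$, a deterministic algorithm finds a matching $A$ with
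$$w(A)\ \ge\ \frac{s}{s+1}\,\mathrm{opt}.$$
It makes at most $4(n\nu)^s$ independence queries, and its running time is $(n\nu)^s$ times a polynomial in $s$ and the input length. It also outputs weights $\pi$ with $\frac{s}{s+1}w\le\pi\le w$ for which $A$ is an exact optimum.

Taking $s=\lceil1/\varepsilon\rceil$ gives the PTAS. The last assertion says that the algorithm is *certified* in the sense of Makarychev and Makarychev [17].

The classical hard instances of [11, 16] give the following bound. It shows that the exponent in Theorem 1 is optimal within a factor of two, and exactly optimal for instances with $\nu$ bounded in terms of $s$.

**Proposition 2.** Suppose a randomized algorithm achieves a ratio greater than $s/(s+1)$ with probability at least $2/3$. Then it needs at least $\frac23\binom{n}{s+1}-1$ queries in the worst case, even for unit weights.

The algorithm of Theorem 1 changes the weights as it runs. We show that ordinary local search also works. An *$s$-move* replaces a matching $A$ by a matching $C$ with $|C\setminus A|\le s$ and $|A\setminus C|\le2s$.

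**Theorem 3.** Suppose that no $s$-move increases the weight of the matching $A$.

- (a) For unit weights, $|A|\ge\frac{s}{s+1}\nu$.
- (b) For arbitrary nonnegative real weights, $w(A)\ge(1-210/\sqrt s)\,\mathrm{opt}$.

Part (a) is tight for graph matching on a path with $2s+1$ edges. For linear matroids, a bound of the form $1-O(1/s)$ in (a) follows from recent work of Hamada and Iwata [9], which uses Pfaffians.

**Corollary 4.** For every fixed $\varepsilon>0$, a nonnegative monotone submodular function on $E$, given by a value oracle, can be maximized over matchings within a factor $1/2-\varepsilon$ in polynomial time.

Here greedy gives $1/3$ [6]. The ratio $1/2-\varepsilon$ was known for matroid intersection [14] and for 2-exchange systems such as graph matchings [4].

The reduction of Dudeja and Grilnberger has overhead $\varepsilon^{-O(1/\varepsilon)}$. They ask whether a non-adaptive reduction with overhead $\mathrm{poly}(1/\varepsilon)$ exists in the $(1-\varepsilon)$ regime. The next theorem gives one. It extends the composition lemma of Bernstein et al. [1] from graph matching to matroid parity.

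**Theorem 5.** Let $R\ge2$. For $i\in\mathbb Z$, let
$$Q_i=\{\ell:R^i\le w(\ell)<R^{i+1}\},\qquad W_i=Q_{i-1}\cup Q_i\cup Q_{i+1}.$$
Let $A_i\subseteq W_i$ be arbitrary matchings with $w(A_i)\ge(1-\delta)\,\mathrm{opt}(W_i)$. Then
$$\mathrm{opt}\Big(\bigcup_iA_i\Big)\ \ge\ (1-10\delta-10/R)\,\mathrm{opt}.$$

### Method

We use the edges of the matroid parity polytope and never need its facets. Adjacent matchings may differ in many lines, but their sizes differ by at most one. We derive this from a gluing lemma, which is a polyhedral form of a special case of the closure theorems of Kobayashi, Murota and Tanaka [12] for M-convex functions on jump systems. We include a short direct proof.

The algorithm raises all weights from zero while maintaining an exactly optimal matching, as in the Hungarian method. Lines outside the current matching rise slightly more slowly than lines inside it. By the edge property, an adjacent matching can catch up only if it differs from the current one in few lines, and all such matchings can be enumerated. For graphs, the idea of perturbing weights to keep augmentations short appears in the scaling algorithms of [8, 2].

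## 2. Edges of the matroid parity polytope

We use three standard facts about polytopes.

- **(P1)** A vertex maximizes a linear function if no adjacent vertex has a larger value.
- **(P2)** The graph of every face is connected, and its edges are edges of the polytope.
- **(P3)** A vertex of a hyperplane section is either a vertex of the polytope or lies on an edge whose ends are strictly on opposite sides of the hyperplane.

Two points of a nonempty set $\mathcal S\subseteq\{0,1\}^N$ are *adjacent in $\mathcal S$* if they span an edge of $\operatorname{conv}\mathcal S$. For $T\subseteq N$, call $\mathcal S$ **thin on $T$** if

1. $x(T)=\sum_{i\in T}x_i$ has the same parity for all $x\in\mathcal S$, and
2. points adjacent in $\mathcal S$ differ in at most two coordinates of $T$.

Thinness is preserved by complementing a coordinate, passing to a face, and deleting a constant coordinate.

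**Lemma 6 (slicing).** Let $\mathcal S$ be thin on $T$, with $x(T)$ even on $\mathcal S$. Let $\sigma(x)=\sum_{i\in T}\pm x_i$ for any fixed signs. Then every $y\in\operatorname{conv}\mathcal S$ with $\sigma(y)=2$ is a convex combination of points $x\in\mathcal S$ with $\sigma(x)=2$.

*Proof.* The function $\sigma$ is even on $\mathcal S$ and changes by at most 2 along an edge. So no edge has its ends strictly on opposite sides of the hyperplane $\sigma=2$. Apply (P3). ∎

**Lemma 7 (gluing).** Let $\mathcal S$ be thin on $T$, and let $u,v\in T$ be distinct. If $\mathcal S'=\{x\in\mathcal S:x_u=x_v\}$ is nonempty, then it is thin on $T'=T\setminus\{u,v\}$.

*Proof.* The parity condition is clear. Suppose that $a,b$ are adjacent in $\mathcal S'$ and differ in $p>2$ coordinates of $T'$.

Restrict $\mathcal S$ to the face obtained by fixing every coordinate on which $a$ and $b$ agree. The points $a,b$ remain adjacent in $\mathcal S'$. If $a_u=b_u$, then both $u$ and $v$ are fixed, so $\mathcal S=\mathcal S'$, contradicting thinness.

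Otherwise, delete the fixed coordinates and complement those where $a$ is 1. This preserves the condition $x_u=x_v$, because $a_u=a_v$. We may thus assume that $a=\mathbf 0$, $b=\mathbf 1$ and $|T'|=p$. In particular, $x(T)$ is even on $\mathcal S$.

By adjacency, there is a linear function $c$ with $c(a)=c(b)=0$ and $c<0$ on $\mathcal S'\setminus\{a,b\}$. Write $j=x(T')$, and call $(j,x_u,x_v)$ the *type* of $x\in\mathcal S$. Since $0<2<p$,
$$c(x)<0\quad\text{for every $x$ of type $(2,0,0)$ or $(2,1,1)$.}\tag{1}$$

*Step 1: the types $(1,1,0)$ and $(3,1,0)$ both occur.* Let $y=\frac2p b$. Apply Lemma 6 to $y$ with $\sigma=j+x_u-x_v$. This writes $y$ as a convex combination of points of types $(2,0,0)$, $(2,1,1)$, $(1,1,0)$ and $(3,0,1)$. Since $c(y)=0$, (1) shows that one of the last two types is used. Since $y_u=y_v$, both are used. The same argument with $\sigma=j-x_u+x_v$ shows that type $(3,1,0)$ occurs.

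Let $x^1$ and $x^3$ maximize $c$ among the points of types $(1,1,0)$ and $(3,1,0)$, respectively.

*Step 2: $c(x^3)<c(x^1)$.* The point $\frac12(a+x^3)$ has $x_v=0$, $x_u=\frac12$ and $j+x_u+x_v=2$. By Lemma 6, it is a convex combination of points of types $(1,1,0)$ and $(2,0,0)$. Each type has total coefficient $\frac12$. By (1), $\frac12c(x^3)<\frac12c(x^1)$.

*Step 3: $c(x^1)<c(x^3)$.* The point $(1-\frac2p)x^1+\frac2pb$ has $x_u=1$, $x_v=\frac2p$ and $j-x_u+x_v=2$. By Lemma 6, it is a convex combination of points of types $(3,1,0)$ and $(2,1,1)$. Their total coefficients are $1-\frac2p$ and $\frac2p$. By (1), $(1-\frac2p)c(x^1)<(1-\frac2p)c(x^3)$.

Steps 2 and 3 contradict each other. ∎

Now let $G\subseteq E$, and let $T$ be a set of matroid elements disjoint from $V(G)$. We call the elements of $T$ *ports*. A *configuration* is a pair $(F,U)$ with $F\subseteq G$ and $U\subseteq T$ such that $V(F)\cup U$ is independent. Let $P(G,T)\subseteq\mathbb R^G\times\mathbb R^T$ be the convex hull of the incidence vectors of the configurations. Thus $P(G,\emptyset)$ is the convex hull of the matchings inside $G$.

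**Lemma 8 (edge lemma).** Let $(F,U)$ and $(F',U')$ be adjacent vertices of $P(G,T)$. Then $|U\triangle U'|\le2$. If $T=\emptyset$, then $\big||F|-|F'|\big|\le1$.

*Proof.* Restrict $M$ to $V(G)\cup T$, and let $r$ be its rank. Take the direct sum with a free matroid on a set $D$ of $r$ new elements, and truncate to rank $r$. The bases of the resulting matroid are the sets $I\cup D'$ with $I$ independent, $D'\subseteq D$ and $|I|+|D'|=r$.

These bases are thin on the whole ground set. Indeed, if two bases differ in more than two elements, symmetric exchange gives two other bases with the same midpoint, so the first two are not adjacent.

Apply Lemma 7 to each line of $G$ in turn. Every family obtained contains the base $D$, so it is nonempty. The final family $\mathcal S$ is thin on $T\cup D$.

Forgetting $D$, and keeping one coordinate for each line, maps $\operatorname{conv}\mathcal S$ onto $P(G,T)$. The preimage of the given edge is a face. Each vertex of that face maps to one of the two ends, and both ends occur. By (P2), some lift of $(F,U)$ is adjacent to some lift of $(F',U')$.

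These lifts differ in at most two elements of $T\cup D$, which proves the first claim. If $T=\emptyset$, they contain $r-2|F|$ and $r-2|F'|$ elements of $D$, which proves the second. ∎

## 3. The approximation scheme

Put $\alpha=s/(s+1)$. A *short augmentation* of a matching $A$ is a matching $C$ with
$$|C|=|A|+1\quad\text{and}\quad|C\setminus A|\le s.$$
Define $d_A(\ell)=1$ for $\ell\in A$ and $d_A(\ell)=\alpha$ otherwise. For every $C\subseteq E$,
$$d_A(C)-d_A(A)=|C|-|A|-\frac{|C\setminus A|}{s+1}.\tag{2}$$
This is positive for every short augmentation. For adjacent vertices, the converse holds.

**Lemma 9.** If $C$ is adjacent to $A$ in $P(G,\emptyset)$ and $d_A(C)>d_A(A)$, then $C$ is a short augmentation of $A$.

*Proof.* By (2), $|C|>|A|$. By Lemma 8, $|C|=|A|+1$. By (2) again, $|C\setminus A|<s+1$. ∎

### The algorithm

Sort the lines as $\ell_1,\dots,\ell_n$ with weights $w_1\ge\dots\ge w_n$, and put $w_{n+1}=0$. Start with $A=\emptyset$ and no active lines. For $i=1,\dots,n$, run the following phase.

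1. Make $\ell_i$ active. Set $\pi(\ell_i)=0$ and $\tau=w_i-w_{i+1}$.
2. Among the short augmentations $C$ of $A$ that use only active lines, find one minimizing
$$t(C)=\frac{\pi(A)-\pi(C)}{d_A(C)-d_A(A)}.$$
3. If there is none, or if $t(C)>\tau$, add $\tau d_A$ to $\pi$ on the active lines and end the phase.
4. Otherwise, add $t(C)d_A$ to $\pi$ on the active lines and subtract the same number $t(C)$ from $\tau$. Set $A=C$ and return to step 2.

After the last phase, output $A$ and $\pi$.

### Proof of Theorem 1

**Invariant.** We show that $A$ always maximizes $\pi$ among the matchings of active lines.

Step 1 preserves this, because the new line has weight zero and subsets of matchings are matchings. The invariant also implies $t(C)\ge0$ in step 2.

Steps 3 and 4 replace $\pi$ by $\pi'=\pi+td_A$, where $t\ge0$ and $t\le t(C')$ for every active short augmentation $C'$. Let $G$ be the set of active lines, and let $C'$ be any vertex adjacent to $A$ in $P(G,\emptyset)$.

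- If $d_A(C')\le d_A(A)$, then $\pi'(C')\le\pi'(A)$ by the invariant.
- Otherwise, $C'$ is a short augmentation by Lemma 9. Then $t\le t(C')$ gives $\pi'(C')\le\pi'(A)$.

By (P1), $A$ maximizes $\pi'$. In step 4 we have $\pi'(C)=\pi'(A)$, so the new matching $C$ also maximizes $\pi'$.

**Approximation.** The step lengths $t$ in phase $j$ sum to $w_j-w_{j+1}$. So the step lengths taken while $\ell_i$ is active sum to $w_i$. In each such step, $\pi(\ell_i)$ rises at rate $\alpha$ or $1$. Hence the final weights satisfy $\alpha w\le\pi\le w$. For every matching $B$,
$$w(A)\ge\pi(A)\ge\pi(B)\ge\alpha\,w(B).$$

**Complexity.** Step 4 increases $|A|$ by one. So there are at most $n+\nu$ iterations, and $A$ takes at most $\nu+1$ values.

For each value of $A$, list all its short augmentations in $E$ once. Each adds $j\le s$ lines and removes $j-1$, so this takes at most
$$\sum_{j=1}^s\binom nj\binom{\nu}{j-1}\le2n^s\nu^{s-1}$$
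queries. The total is at most $4(n\nu)^s$.

All values of $\pi$ and $\tau$ lie in $[0,w_1]$. By (2), each iteration multiplies a common denominator of $w$, $\pi$ and $\tau$ by an integer at most $s+1$. So all numbers have polynomial length. ∎

### Proof of Proposition 2

Let $k=s+1\le n$. For each set $B$ of $k$ lines, define $M_B$ to have these independent sets:

- all sets of fewer than $2k$ elements;
- all sets of $2k$ elements that are not unions of lines;
- the set $V(B)$.

To see that $M_B$ is a matroid, it suffices to check the exchange axiom for independent sets $I\not\subseteq J$ with $|I|=2k-1$ and $|J|=2k$. Then $|J\setminus I|\ge2$, while at most one element completes $I$ to a union of lines. So some element of $J\setminus I$ can be added.

On $M_B$, a ratio above $(k-1)/k$ requires the output $B$. Fix the random bits of an algorithm that makes at most $q$ queries. Run it for at most $q$ queries, answering as though no union of $k$ lines were independent. These answers are correct for all but at most $q$ choices of $B$, and the output is correct for at most one of the remaining choices. For uniformly random $B$, the success probability is therefore at most $(q+1)/\binom nk$. ∎

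## 4. Local search

**Proof of Theorem 3(a).** The matching $A$ has no short augmentation. By Lemma 9 and (P1), it maximizes $d_A$. So $|A|=d_A(A)\ge d_A(B)\ge\alpha|B|$ for every matching $B$. ∎

For part (b), we use the standard parametric simplex path.

**Lemma 10.** Let $g,h$ be affine functions on a polytope, let the vertex $x_0$ maximize $g$, and let $\tau>0$. There is a path $x_0,\dots,x_N$ along edges such that $h$ strictly increases, each $x_i$ maximizes $g+t_ih$ for some $t_i\in[0,\tau]$, and $x_N$ maximizes $g+\tau h$.

*Proof.* Put $t_0=0$. Given $x_i$, let $t$ be the largest number in $[t_i,\tau]$ for which $x_i$ maximizes $g+th$. If $t=\tau$, stop.

Otherwise, by (P1) and finiteness, some adjacent vertex $y$ beats $x_i$ for parameters arbitrarily close to $t$ from above. Then $y$ maximizes $g+th$, and $h(y)>h(x_i)$. Put $x_{i+1}=y$ and $t_{i+1}=t$. The process ends because $h$ increases. ∎

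Fix a matching $A$. For a matching $Z$ disjoint from $A$, define
$$\kappa(Z)=\min\{w(X):X\subseteq A,\ (A\setminus X)\cup Z\text{ is a matching}\}.$$
This is the cost of inserting $Z$, and it is monotone in $Z$. When $w(Z)>0$, put $\rho(Z)=\kappa(Z)/w(Z)$.

The minimum is attained with $|X|\le2|Z|$. To see this, take a minimizer $X$ and extend $V((A\setminus X)\cup Z)$ to a base of $V(A\cup Z)$. This base has at least $2|A|$ elements, so it omits at most $2|Z|$ elements of $V(A)$. Only the lines containing these elements need to be removed.

The next lemma shrinks a large exchange with little loss.

**Lemma 11.** Let $Y$ be a matching disjoint from $A$, consisting of $m\ge400$ lines of positive weight. Suppose $0<\rho(Y)\le\rho(Z)$ for all nonempty $Z\subseteq Y$. Then some nonempty $Z\subseteq Y$ satisfies
$$|Z|\le\tfrac56m\quad\text{and}\quad\rho(Z)\le\big(1+18/\sqrt m\big)\rho(Y).$$

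*Proof.* Multiply the weights in $Y$ by $\rho(Y)$. This leaves $\kappa$ unchanged and scales all ratios equally. So we may assume that $\kappa(Y)=w(Y)$ and that $\kappa(Z)\ge w(Z)$ for all $Z\subseteq Y$.

**Choosing the ports.** Let $\Lambda$ be the total weight of the $\lceil m/3\rceil$ lightest lines of $Y$, and let $\delta=4/\sqrt m\le1/5$. Let $k$ be the least number such that the $k$ lightest lines weigh at least $\delta\Lambda$.

If $k-1\ge m/6$, let $Z$ be $Y$ without its $k-1$ lightest lines. Then $|Z|\le5m/6$, $\kappa(Z)\le w(Y)$ and $w(Z)\ge(1-\delta)w(Y)$. So $\rho(Z)\le1+2\delta$, and we are done.

Assume now that $k-1<m/6$. Let $K$ consist of the $k$ lightest lines, and let $\mu$ be the largest weight in $K$. More than $m/6$ of the lines counted in $\Lambda$ have weight at least $\mu$. Hence $\mu\le6\Lambda/m$. Also $\delta\Lambda\le w(K)\le\delta\Lambda+\mu$. It follows that
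$$\frac{4w(K)}{\Lambda}\le\frac{16}{\sqrt m}+\frac{24}{m}\le\frac{18}{\sqrt m},\qquad\frac{12\mu}{w(K)}\le\frac{18}{\sqrt m}<1.\tag{3}$$

**A path of configurations.** Work in $P(G,T)$ with $G=A\cup(Y\setminus K)$ and $T=V(K)$. Write a configuration as $((A\setminus X)\cup Z,\,U)$, where $X\subseteq A$ and $Z\subseteq Y\setminus K$. For a port $e$, let $\ell(e)$ be the line containing it. Define the affine functions
$$g=w(Z)-w(X),\qquad p=\sum_{e\in U}w(\ell(e)),\qquad h=p-\frac{6\mu}{m}|Z|.$$

Every configuration has $g\le0$, because $w(X)\ge\kappa(Z)\ge w(Z)$. At $x_0=(A,\emptyset)$ we have $g=h=0$. Apply Lemma 10 from $x_0$ with $\tau=2$.

By Lemma 8, each step increases $p$ by at most $2\mu$. Since $h$ increases, each step increases $|Z|$ by less than $m/3$.

**Case 1: the path reaches $|Z|\ge m/3$.** At the first such vertex, $|Z|<2m/3$ and $w(Z)\ge\Lambda$. Comparing this vertex with $x_0$ gives $g+th\ge0$ for some $t\in[0,2]$. Therefore
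$$\kappa(Z)-w(Z)\le-g\le2p\le4w(K).$$
By (3), $Z$ has the required ratio.

**Case 2: the last vertex has $|Z|<m/3$.** A cheapest insertion of all of $Y$ gives a configuration with $g=-w(K)$ and $p=2w(K)$. For that configuration, $g+2h\ge3w(K)-12\mu$. The last vertex maximizes $g+2h$, so it satisfies
$$g+2p\ge3w(K)-12\mu.$$

At this vertex, let $K'$ be the set of lines of $K$ with both elements in $U$. Then $p\le w(K)+w(K')$, and hence
$$g+2w(K')\ge w(K)-12\mu.$$

Put $Z'=Z\cup K'$ and $\xi=\kappa(Z')-w(Z')\ge0$. Since $(A\setminus X)\cup Z'$ is a matching,
$$\xi\le-g-w(K')\le12\mu-w(K)+w(K').$$
Thus $\xi\le12\mu$ and $w(Z')\ge w(K')\ge w(K)-12\mu+\xi>0$. By (3),
$$\rho(Z')-1\le\frac{\xi}{w(K)-12\mu+\xi}\le\frac{12\mu}{w(K)}\le\frac{18}{\sqrt m}.$$
Finally, $|Z'|<m/3+m/6+1\le5m/6$. ∎

**Proof of Theorem 3(b).** The claim is trivial for $s<400$, so assume $s\ge400$. Let $B$ be an optimal matching with no lines of weight zero. We may assume $B\setminus A\ne\emptyset$.

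Local optimality gives $\rho(Z)\ge1$ for every nonempty $Z\subseteq B\setminus A$ with $|Z|\le s$. Since $\kappa$ is monotone, $\rho$ is positive on all nonempty subsets of $B\setminus A$.

Start with $Y=B\setminus A$, and repeat the following while $|Y|>s$. If some nonempty subset of $Y$ has smaller ratio, replace $Y$ by it. Otherwise, replace $Y$ by the subset from Lemma 11.

The sizes at which Lemma 11 is applied all exceed $s$, and each is at most $5/6$ of the previous one. The final set has ratio at least 1. Hence
$$1\le\rho(B\setminus A)\exp\Big(\frac{18}{\sqrt s}\sum_{j\ge0}(5/6)^{j/2}\Big)\le\rho(B\setminus A)\,e^{210/\sqrt s}.$$
So $w(A\setminus B)\ge\kappa(B\setminus A)\ge(1-210/\sqrt s)\,w(B\setminus A)$. Adding $w(A\cap B)$ proves the claim. ∎

**Proof of Corollary 4.** We use the usual linearization by marginal values, as in [14]. Let $f$ be the objective, assume $\varepsilon<1$, and put $s=\lceil(210/\varepsilon)^2\rceil$.

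Start from the best matching with one line. Make $s$-moves as long as one increases $f$ by a factor greater than $1+\varepsilon/n$. The optimum is at most $n$ times the starting value, so there are $O(\varepsilon^{-1}n\log n)$ moves.

Let $A$ be the result, let $B$ be optimal, and put $\eta=\varepsilon f(A)/n$. Order $A\cup B$ with $A$ first. Let $u(\ell)\ge0$ be the marginal value of $\ell$ with respect to its predecessors. By submodularity,
$$f(S)\ge f(\emptyset)+u(S)\qquad\text{for all }S\subseteq A\cup B,$$
with equality for $S=A$ and $S=A\cup B$. So every $s$-move from $A$ to $C\subseteq A\cup B$ satisfies $u(C)\le u(A)+\eta$.

Define $w=u$ on $A$ and $w=\max(u-\eta,0)$ on $B\setminus A$. No $s$-move inside $A\cup B$ increases $w$. Indeed, we may discard the added lines with $w=0$, and if any added line remains, then $w(C)\le u(C)-\eta\le w(A)$.

Theorem 3(b), applied to the lines $A\cup B$, gives
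$$f(A)\ge w(A)\ge(1-\varepsilon)\big(u(B\setminus A)-n\eta\big)\ge(1-\varepsilon)\big(f(B)-(1+\varepsilon)f(A)\big).$$
Thus $f(A)\ge\frac{1-\varepsilon}{2}f(B)$. ∎

## 5. A reduction with polynomial aspect ratio

For $c\in\mathbb R^G\times\mathbb R^T$, let $\varphi(c)$ be the maximum of $c$ over $P(G,T)$. The edge lemma limits how much two groups of ports can interact.

**Lemma 12.** Let $y,y'$ be nonnegative vectors supported on disjoint subsets of $T$. Then
$$\varphi(c+y+y')-\varphi(c+y)-\varphi(c+y')+\varphi(c)\le|\operatorname{supp}y|\cdot\|y'\|_\infty.$$

*Proof.* By adding the coordinates of $y$ one at a time, we may assume that $y=\eta\mathbf 1_u$ for a single port $u$. If no configuration contains $u$, the left side is zero.

Otherwise, let $\beta(c)$ be the best value of $c$ on configurations containing $u$, minus its best value on configurations avoiding $u$. Then
$$\varphi(c+y)-\varphi(c)=\max(\beta(c)+\eta,0)-\max(\beta(c),0).$$
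This is a nondecreasing, 1-Lipschitz function of $\beta(c)$. So it suffices to prove $\beta(c+y')\le\beta(c)+\mu$, where $\mu=\|y'\|_\infty$.

The function $g=c-\beta(c)\mathbf 1_u$ has a maximizing vertex that avoids $u$. Apply Lemma 10 from that vertex, with $h=y'-\mu\mathbf 1_u$ and $\tau=1$. By Lemma 8, an edge that adds $u$ changes at most one other port, so it does not increase $h$. The path therefore never adds $u$. Hence $0\ge\beta(g+h)=\beta(c+y')-\beta(c)-\mu$. ∎

**Proof of Theorem 5.** We replace one weight class at a time, following the scheme of [1]. Let $A^*=\bigcup_iA_i$, and start with an optimal matching $B$ having no lines of weight zero.

For each nonempty class $Q_i$ in turn, define from the current $B$
$$K=(B\cap Q_i)\setminus A^*,\quad H=\{\ell\in B:w(\ell)\ge R^{i+2}\},\quad L=\{\ell\in B:w(\ell)<R^{i-1}\}.$$
Put $G=A_i\cup((B\cap W_i)\setminus K)$ and $T=V(K\cup H\cup L)$. The sets $G,K,H,L$ are pairwise disjoint.

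Let $c$ equal $w$ on $G$ and zero on $T$. For $S\subseteq K\cup H\cup L$, let $y_S$ put weight $w(\ell)$ on both elements of each $\ell\in S$. Define
$$\Phi(S)=\varphi(c+y_S)-w(S).$$

In a configuration, a line $\ell\in S$ contributes $w(\ell)$ to this expression if both its elements are present, and at most zero otherwise. So $\Phi(S)\le\mathrm{opt}(G\cup S)$. We also have $\Phi(\emptyset)\ge w(A_i)$ and $\Phi(K\cup H\cup L)\ge w(B)$. In particular,
$$\Phi(K)-\Phi(\emptyset)\le\delta\,\mathrm{opt}(W_i).$$

Two applications of Lemma 12 give
$$\begin{aligned}
\Phi(K\cup H\cup L)-\Phi(H\cup L)&\le\Phi(K\cup L)-\Phi(L)+2|H|R^{i+1},\\
\Phi(K\cup L)-\Phi(L)&\le\Phi(K)-\Phi(\emptyset)+2|K|R^{i-1}.
\end{aligned}$$
Replace $B$ by an optimal matching inside $G\cup H\cup L$. By these inequalities, the weight drops by at most
$$\delta\,\mathrm{opt}(W_i)+2|H|R^{i+1}+2w(K)/R.\tag{4}$$
The new matching avoids $K$, and all its new lines belong to $A^*$. So $B\subseteq A^*$ after all classes are processed.

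It remains to sum (4). Let $\nu(\theta)$ be the maximum size of a matching among the lines of weight at least $\theta$. The greedy matching restricts to a maximal matching among these lines, and every maximal matching has at least half the maximum size. Hence $\int_0^\infty\nu(\theta)\,d\theta\le2\,\mathrm{opt}$. Since $R\ge2$ and $\nu(\theta)$ is nonincreasing,
$$\sum_iR^i\nu(R^i)\le2\int_0^\infty\nu(\theta)\,d\theta\le4\,\mathrm{opt}.$$

We bound the three terms of (4) separately.

- We have $\mathrm{opt}(W_i)\le R^{i-1}\nu(R^{i-1})+\int_{R^{i-1}}^{R^{i+2}}\nu(\theta)\,d\theta$. So the first terms sum to at most $10\delta\,\mathrm{opt}$.
- We have $|H|\le\nu(R^{i+2})$. So the second terms sum to at most $8\,\mathrm{opt}/R$.
- The sets $K$ are disjoint subsets of the initial matching. So the third terms sum to at most $2\,\mathrm{opt}/R$. ∎

**The question of Dudeja and Grilnberger.** We use the unfolding and refolding theorem of [3]. It converts a matroid intersection instance with positive integer weights into an unweighted instance with $w(e)$ copies of each element $e$. Given any $\gamma$-approximate unweighted solution, the original elements having a copy in it contain a $\gamma$-approximate weighted solution.

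Take $\varepsilon\le1/2$ and $R=1/\varepsilon$. In each $W_i$, replace $w(e)$ by $\lfloor w(e)/(\varepsilon R^{i-1})\rfloor$. These are positive integers at most $\varepsilon^{-4}$, and the rounding loses at most a factor $1-\varepsilon$.

Unfold each $W_i$, and solve the unweighted instances independently within a factor $1-\varepsilon$. Together they have at most $3\varepsilon^{-4}n$ elements. Keep every original element that has a copy in one of the solutions. By Theorem 5 with $\delta=2\varepsilon$, the kept elements contain a common independent set of weight at least $(1-30\varepsilon)\,\mathrm{opt}$. As in [3], the final solution is then extracted from the kept elements.

This is a non-adaptive reduction with aspect ratio $\varepsilon^{-4}$, which answers their question.

## 6. A remaining question

Theorem 3(b) uses exchanges of size $O(1/\varepsilon^2)$, whereas Theorems 1 and 3(a) need only size $O(1/\varepsilon)$. We do not know whether size $O(1/\varepsilon)$ suffices for plain local search with arbitrary weights.

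## References

1. A. Bernstein, J. Chen, A. Dudeja, Z. Langley, A. Sidford, T.-W. Tu. Matching composition and efficient weight reduction in dynamic matching. SODA 2025.
2. R. Duan, S. Pettie. Linear-time approximation for maximum weight matching. *J. ACM* 61, 2014.
3. A. Dudeja, M. Grilnberger. A weighted-to-unweighted reduction for matroid intersection. IPCO 2026; arXiv:2602.15702.
4. M. Feldman, J. Naor, R. Schwartz, J. Ward. Improved approximations for $k$-exchange systems. ESA 2011.
5. M. Feldman, J. Ward. Submodular maximization over a matroid $k$-intersection: multiplicative improvement over greedy. arXiv:2602.08473, 2026.
6. M. Fisher, G. Nemhauser, L. Wolsey. An analysis of approximations for maximizing submodular set functions II. *Math. Programming Study* 8, 1978.
7. T. Fujito. A 2/3-approximation of the matroid matching problem. ISAAC 1993.
8. H. Gabow, R. Tarjan. Faster scaling algorithms for general graph matching problems. *J. ACM* 38, 1991.
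9. K. Hamada, S. Iwata. A shortest augmenting path algorithm for linear matroid parity. arXiv:2610.03030, 2026.
10. S. Iwata, Y. Kobayashi. A weighted linear matroid parity algorithm. *SIAM J. Comput.* 51, 2022.
11. P. Jensen, B. Korte. Complexity of matroid property algorithms. *SIAM J. Comput.* 11, 1982.
12. Y. Kobayashi, K. Murota, K. Tanaka. Operations on M-convex functions on jump systems. *SIAM J. Discrete Math.* 21, 2007.
13. B. Korte, D. Hausmann. An analysis of the greedy heuristic for independence systems. *Ann. Discrete Math.* 2, 1978.
14. J. Lee, M. Sviridenko, J. Vondrák. Submodular maximization over multiple matroids via generalized exchange properties. *Math. Oper. Res.* 35, 2010.
15. J. Lee, M. Sviridenko, J. Vondrák. Matroid matching: the power of local search. STOC 2010; *SIAM J. Comput.* 42, 2013.
16. L. Lovász. The matroid matching problem. In *Algebraic Methods in Graph Theory*, North-Holland, 1981.
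17. K. Makarychev, Y. Makarychev. Certified algorithms: worst-case analysis and beyond. ITCS 2020.
18. N. Singer, T. Thiery. Better approximation for weighted $k$-matroid intersection. STOC 2025.
19. N. Singer, T. Thiery. Submodular maximization over many matroids via ordered local search. arXiv:2607.00843, 2026.
20. J. A. Soto. A simple PTAS for weighted matroid matching on strongly base orderable matroids. *Discrete Appl. Math.* 164, 2014; arXiv:1102.3491.
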